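\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.5in,9in},centering]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\xx}{\mathbf x}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Nonlinear metastability of the dipole]{Nonlinear metastability and convergence to quasi-stationary dipole states for the 2D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weakly viscous flows on the square torus are observed to settle on a nearly steady pair of vortices, whose profile then changes on the viscous time scale. We prove this for the full nonlinear Navier-Stokes equation, in the class of vorticities that are odd across the separatrices of the dipole $\cos x+\cos y$. The dipole lies on an infinite-dimensional manifold of steady Euler flows. As the viscosity $\nu$ tends to zero, solutions that start on this manifold move along it, for all time, according to a nonlinear and nonlocal averaged equation. Every solution that starts within $\eps$ of the dipole in $L^2$ reaches the manifold by the time $\eps^\beta/\nu$, up to an error that vanishes with $\nu$. The admissible size of $\eps$ does not depend on $\nu$. As a consequence, every solution in the class whose vorticity has one sign in each cell, however far from the dipole, becomes quasi-stationary after a finite number of viscous times.
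\end{abstract}

\section{Introduction}

In simulations of decaying two-dimensional turbulence on a square torus, the flow usually organizes itself into two opposite vortices, a dipole, and for special data into a parallel flow, a bar state \cite{MSM,YMC}. These states are very nearly steady solutions of the Euler equation. Their vorticity is a nonlinear function of their stream function, and this function changes slowly. Beck and Wayne \cite{BW} proposed to explain such behavior by a manifold of slowly evolving states which attracts other solutions at a much faster rate. They established the fast rate for a model of the linearization about the bar states, and left two problems open: the nonlinear equation, and the dipoles. In this paper we treat the nonlinear equation near the dipole, for perturbations whose size is independent of the viscosity.

Consider the vorticity equation on $\T^2=(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $\xx=(x,y)$. In the slow time $\tau=\nu t$, which we use throughout, it reads
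\begin{equation}\label{NS}
\dot\omega+\nu^{-1}u\cdot\nabla\omega=\Delta\omega,\qquad u=(\partial_y\psi,-\partial_x\psi),\qquad -\Delta\psi=\omega ,
\end{equation}
where the dot denotes $\partial_\tau$. The dipole is the exact solution $e^{-\tau}\Psi_*$, with $\Psi_*=\frac12(\cos x+\cos y)$. It is positive in the cell $Q=\{|x|+|y|<\pi\}$. We work in the space
\[
\cH=\{\omega\in L^2(\T^2):\ \omega(\pi-y,\pi-x)=\omega(y+\pi,x-\pi)=-\omega(x,y)\}
\]
of functions that are odd across the sides of $Q$. This space is invariant under \eqref{NS}, and its elements are even in $\xx$. The lowest eigenvalue of $-\Delta$ on $\cH$ is $1$. It is simple, with eigenfunction $\Psi_*$, and the next eigenvalue is $4$.

The multiples of $\Psi_*$ cannot attract all nearby solutions rapidly, because they are surrounded by other steady Euler flows, on which only the viscosity acts. These have the form $\Omega=MF(\Psi)$, where $-\Delta\Psi=F(\Psi)$ and $M$ is an amplitude. We denote by $\cM$ the set of those for which $F'$ is close to $1$; see \S\ref{S2}. If $\Pi$ denotes the time average over the streamlines of $\Psi$, the expected law of motion on $\cM$ is
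\begin{equation}\label{AV}
\Omega(\tau)\in\cM,\qquad \Pi(\dot\Omega-\Delta\Omega)=0 .
\end{equation}
This equation does not contain $\nu$. It is nonlinear and nonlocal, since the streamlines are determined by $\Omega$ and move with it. We prove three results.
\begin{itemize}
\item Equation \eqref{AV} has global solutions, and they are the limits of solutions of \eqref{NS} as $\nu\to0$, uniformly for all time (Theorem \ref{T1}).
\item If $\|\omega_0-\Psi_*\|_{L^2}=\eps\le\eps_0$, then for all $\tau\geq\eps^\beta$ the solution of \eqref{NS} agrees with a solution of \eqref{AV}, up to an error that tends to zero with $\nu$. The constants $\eps_0,\beta>0$ do not depend on $\nu$ (Theorem \ref{T2}).
\item The same conclusion holds, after a finite slow time, for every $\omega_0\in\cH$ that is nonnegative in $Q$ (Theorem \ref{T3}).
\end{itemize}
Thus, in the inviscid limit, the unsteady part of the flow is exactly zero after a finite slow time. Viscous decay alone would only make it exponentially small in $\tau$.

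Two obstacles have to be overcome. The first is the factor $\nu^{-1}$ in \eqref{NS}: a perturbation of fixed size is followed over $1/\nu$ turnover times, so its nonlinear self-interaction is never a small correction. We compare $\omega$ with $\Omega$ through Arnold's energy-Casimir functional \cite{Ar}, with a Casimir that changes in time. The transport term then drops out exactly. The second obstacle is that the point of $\cM$ to which the solution converges is not known in advance. We find it by a Newton iteration carried out along the solution. Each step waits for a time $\eps^\beta$, during which mixing removes most of the unsteady part, and then absorbs what is left into the profile $F$. This reduces the error from $\eps$ to $\eps^{1+\beta}$, so the waiting times are summable.

Much is now known about bar states. Rapid decay for the full linearization was proved in \cite{LX,IMM,WZZ}. On non-square tori, nonlinear results hold for perturbations that shrink with $\nu$, the largest being of size $\nu^{1/3}$ in $H^3$ \cite{CJWZ}. On the square torus the bar states have non-parallel steady neighbors \cite{CEW}, and the selection between bars and dipoles has been studied in a truncated model \cite{BCS}. The results we know for dipoles are linear. Lin and Xu \cite{LX} obtained qualitative decay on a subspace, by the spectral method of \cite{CKRZ}. Dahne and Jia \cite{DJ} recently proved inviscid damping for the Euler equation linearized at $\Psi_*$. Theorems \ref{T2} and \ref{T3} use one consequence of their work, the absence of nonzero eigenvalues, while Theorem \ref{T1} does not depend on it. Averaging over streamlines is classical for passive scalars \cite{RY,FW}; see also \cite{DJS}. Equations of the type \eqref{AV} were derived formally in plasma physics by Grad and Hogan \cite{GH}. The local structure of the set of steady states was studied, in annular domains, in \cite{CS}, and Arnold's functional was used to control a vanishing viscosity limit in \cite{GS}.

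In \S\ref{S2} we construct $\cM$ and describe its streamlines. In \S\ref{S3} we solve \eqref{AV} and justify it. Convergence to $\cM$ is proved in \S\ref{S4}, and \S\ref{S5} lists some remaining questions.

\section{Slow states}\label{S2}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\T^2)$, and $|\cdot|_p$ for the norm of $L^p(0,1)$. Let $\cH_s$ consist of the functions in $\cH$ that are even in $x$, even in $y$, and symmetric in $(x,y)$. The critical set of $\Psi_*$ is $Z=\{0,\pi\}^2$, made of two centers and two saddles. The gradient of any $C^1$ function in $\cH$ vanishes on $Z$, and $\varrho=|\nabla\Psi_*|$ is comparable to the distance from $Z$.

A \emph{profile} is a bounded function $m$ on $(0,1)$, extended evenly, and we put $F(s)=\int_0^sm$. We call $m$ \emph{admissible} if there is $\Psi\in\cH_s$ near $\Psi_*$ with
\begin{equation}\label{steady}
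-\Delta\Psi=F(\Psi),\qquad \Psi(0)=1 .
\end{equation}
As a function on $\T^2$, $m$ means $m(\Psi)$, and similarly for other functions of $s$. Below, $\delta_0$ is a small constant that may be decreased finitely many times.

\begin{Lemma}\label{Lsteady}
If $\delta=|\tilde m-1|_\infty\le\delta_0$, there is a unique small constant $c$ for which $m=\tilde m+c$ is admissible. The solution $\Psi$ is unique near $\Psi_*$, and $|c|+\|\Psi-\Psi_*\|_{C^{2,1/2}}\le C\delta$. For $p=2,4$, the map $\tilde m\mapsto(c,\Psi)$ is Lipschitz from $L^2(0,1)$ to $\mathbb R\times W^{2,p}$, and
\[
\cB_m(e,c)=(-\Delta-m)e-c\Psi
\]
is an isomorphism from $\{e\in\cH\cap W^{2,p}:e(0)=0\}\times\mathbb R$ onto $\cH\cap L^p$, with uniform bounds.
\end{Lemma}

\begin{proof}
The operator $\cB_1$ is invertible because the eigenvalue $1$ is simple and $\Psi_*(0)\ne0$. Extend $\tilde m$ by $1$ outside $[-1,1]$, let $\tilde F$ be its primitive, and write $\Psi=\Psi_*+e$. Then \eqref{steady} becomes $\cB_1(e,c)=\tilde F(\Psi)-\Psi+ce$, and $\tilde F(s)-s$ has Lipschitz constant at most $\delta$. The contraction principle and elliptic regularity give the solution and the bounds. In particular $|\nabla(\Psi-\Psi_*)|\le C\delta\varrho$. Hence $\Psi$ has critical set $Z$, and $0<\Psi\le1$ in $Q$, so the extension plays no role. Finally, $\cB_m$ is a small perturbation of $\cB_1$.
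\end{proof}

Set $\ell(s)=1+|\log s|$ and $d_*=(1-s)/\ell$, and define
\[
\|p\|_\cX=|p|_\infty+|d_*^{1/2}p_s|_2,\qquad
\cM_\delta=\{MF(\Psi):\ M\in\mathbb R,\ m\text{ admissible},\ \|m-1\|_\cX\le\delta\},\qquad \cM=\cM_{\delta_0}.
\]
For $0<|s|<1$ the level set $\{\Psi=s\}$ is a single closed curve. Put
\[
T(s)=\oint_{\Psi=s}\frac{dl}{|\nabla\Psi|},\qquad \Pi f(s)=\frac1{T}\oint_{\Psi=s}\frac{f\,dl}{|\nabla\Psi|},\qquad d(s)=\Pi|\nabla\Psi|^2 .
\]
Then $\Pi$ is an orthogonal projection in $L^2$ and a contraction in every $L^p$. With $Y=\nabla\Psi/|\nabla\Psi|^2$, the divergence theorem gives
\begin{equation}\label{ds}
\partial_s(T\,\Pi f)=T\,\Pi\dv(fY).
\end{equation}
Let $X=\Psi_y\partial_x-\Psi_x\partial_y$. Let $\theta$ be $2\pi/T$ times the travel time along $X$ from the positive $x$-axis, so that $X=(2\pi/T)\partial_\theta$.

\begin{Lemma}\label{Lgeom}
Let $m$ be admissible, with $\delta=|m-1|_\infty\le\delta_0$. The following hold for $0<s<1$.
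\begin{itemize}
\item[(a)] $T\asymp\ell$, $d\asymp d_*$, and $F(1)s/d=(1-s)^{-1}+O(1)$.
\item[(b)] $-T_s\asymp1/s$, and $T_s/T\to-\frac12$ as $(s,\delta)\to(1,0)$.
\item[(c)] $(s,\theta)$ are $C^1$ coordinates on $Q\setminus\{0\}$, with area element $T\,ds\,d\theta/2\pi$, and $|\partial_s\xx|\le C/(s|\xx|)$. If $r=2\sqrt{(1-s)/F(1)}$, the Euclidean metric near $0$ equals $dr^2+r^2d\theta^2$ up to a relative error $O(r^2)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Near a saddle, in coordinates $(a,b)$ along the separatrices, $\Psi$ vanishes on both axes and $\partial_a\partial_b\Psi$ is close to a nonzero constant. Hence $|\Psi|\asymp|ab|$, $T\asymp\ell$, and $\oint\varrho^{-3}dl\le C/s$ for $s\le\frac12$. Also $Td=\int_{\Psi>s}F(\Psi)\asymp1-s$.

Near the origin let $e=\Psi-\Psi_*+\frac14(F(1)-1)|\xx|^2$. We claim that
\begin{equation}\label{center}
|\nabla^ke|\le C\delta|\xx|^{4-k},\qquad k=0,1,2.
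\end{equation}
We have $\Delta e(0)=0$ and $|\nabla\Delta e|\le C\delta|\xx|$, so the circular mean of $e$ is $O(\delta|\xx|^4)$. Let $\vartheta$ be the polar angle. The function $z=\partial_\vartheta e$ vanishes on the sides of the sector $0<\vartheta<\pi/4$, and
\[
(-\Delta-m)z=(m-1)\partial_\vartheta\Psi_*=O(\delta|\xx|^4\sin4\vartheta).
\]
In the part of the sector where $|\xx|<\frac12$, comparison with the supersolution $C\delta(|\xx|^4-|\xx|^5)\sin4\vartheta$ gives $z=O(\delta|\xx|^4)$. This proves \eqref{center} for $k=0$, and interior estimates at scale $|\xx|$ give the other cases. Thus $\Psi=1-\frac14F(1)|\xx|^2+O(|\xx|^4)$, and the expansion may be differentiated twice. This completes the proof of (a).

Let $D=\dv Y$, and let $D_*,T_*$ belong to $\Psi_*$. Since $D$ would vanish for a function $1-c|\xx|^2$, \eqref{center} gives $|D|\le C$ and $|D-D_*|\le C\delta$ near the origin. Elsewhere in $Q$ we have $|D|\le C\varrho^{-2}$ and $|D-D_*|\le C\delta\varrho^{-2}$. By \eqref{ds}, $T_s=T\,\Pi D$. Rescale by $\sqrt s$ at the saddles and by $\sqrt{1-s}$ at the origin. Dominated convergence then shows that $s|T_s-\partial_sT_*|\to0$ uniformly as $\delta\to0$. Now $T_*=8K(\sqrt{1-s^2})$, where $K$ is the complete elliptic integral, and this function satisfies (b).

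For (c), write $Y=\partial_s+b\,\partial_\theta$. Then $D=T_s/T+\partial_\theta b$, and $b=0$ on the $x$-axis. Therefore $|b|\le C\,\Pi|D|\le C/(sT)$, and $|\partial_s\xx|\le C/\varrho+C\varrho/s$. Near the origin $b$ is bounded, which together with the expansion of $\Psi$ gives the form of the metric.
\end{proof}

The last lemma of this section uses the seminorm $[f]=\sup|\nabla f|/\varrho$.

\begin{Lemma}\label{Lavg}
Let $f\in\cH\cap C^1$.
\begin{itemize}
\item[(a)] $|f-f(0)\Psi|\le C[f]\,|\Psi|(1-|\Psi|)$ and $|\partial_s\Pi f|\le C[f]$.
\item[(b)] If $|\Delta f|\le A\varrho^{1/2}$, then $[f]\le CA^{4/5}\|\Delta f\|_{L^1}^{1/5}$.
\item[(c)] If $m(\tau)$ is admissible, $m(\tau)\in\cX$ and $\dot m\in L^2_\tau L^2$, then $|\dot d|\le C|\dot m|_2\,d$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) For the first bound, integrate $\nabla f$ from the nearest center, or from the nearest side of $Q$, where $f=0$. It implies $|f-\Pi f|\le C[f]\varrho^2$. The second bound follows by applying \eqref{ds} at $s_0$ to $f-\Pi f(s_0)$, since $|D|\le C\varrho^{-2}$.

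(b) Let $\mathbf z\in Z$ be the point nearest to $\xx$. Since $\nabla f(\mathbf z)=0$, the Green representation gives
\[
\frac{|\nabla f(\xx)|}{|\xx-\mathbf z|}\le C\int\frac{|\Delta f(\mathbf y)|\,d\mathbf y}{|\xx-\mathbf y||\mathbf z-\mathbf y|}\le C\eta^{1/2}A+C\eta^{-2}\|\Delta f\|_{L^1}.
\]
Here we have separated the discs of radius $\eta$ about $\xx$ and $\mathbf z$. It remains to optimize in $\eta$.

(c) We have $\cB_m(\dot\Psi,0)=\dot F(\Psi)$, so $\|\dot\Psi\|_{C^1}\le C|\dot m|_2$. The function $\dot\Psi$ vanishes on $Z$, and $\dot F$ is $\frac12$-H\"older with constant $C|\dot m|_2$. Applying (b) to $\dot\Psi-\dot F(1)\Psi_*$ gives $[\dot\Psi]\le C|\dot m|_2$. The area of $\{\Psi>s\}$ has derivatives $-T$ in $s$ and $T\,\Pi\dot\Psi$ in $\tau$. Hence $\dot T=-T\,\Pi\dv(\dot\Psi Y)$, and $|\dot T|\le C|\dot m|_2T$ by (a). We conclude using $Td=\int_s^1FT$.
\end{proof}

\section{Slow motion via averaging}\label{S3}

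The goal of this section is the following theorem.

\begin{Theorem}\label{T1}
There are $\delta_1>0$ and a function $\varpi$, with $\varpi(a)\to0$ as $a\to0$, such that the following holds. For every $\Omega_0\in\cM_{\delta_1}$ with amplitude $M\in[\frac12,2]$, equation \eqref{AV} has a solution $\Omega(\tau)\in\cM$, $\tau\geq0$, with $\Omega(0)=\Omega_0$. Every solution of \eqref{NS} with $\omega_0\in\cH$ satisfies
\[
\|\omega(\tau)-\Omega(\tau)\|\le\varpi\big(\|\omega_0-\Omega_0\|+\nu\big)\,e^{-\tau}\qquad\text{for all }\tau\geq0 .
\]
\end{Theorem}

Other amplitudes are covered by scaling, since multiplying $\omega$ by a positive constant only changes $\nu$ in \eqref{NS}. The sign of $M$ is reversed by the translation by $(\pi,\pi)$.

\subsection{The equation for the profile}

For $\Omega=MF(\Psi)$ put $\mu=\dot M/M$, $j=d\,m_s$ and $\zeta=\dot\Psi+\mu\Psi+F(\Psi)$. A direct computation gives
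\[
R:=\Delta\Omega-\dot\Omega=M\Delta\zeta,\qquad -\Delta\zeta=\dot F+\mu(F-sm)+m\zeta-m_s|\nabla\Psi|^2 .
\]
Thus \eqref{AV} leads to the system
\begin{gather}
\dot F=j+\mu(sm-F)-m\Pi\zeta,\qquad \mu=\zeta(0)-F(1),\label{Feq}\\
-\Delta\zeta-m(1-\Pi)\zeta=S:=j-m_s|\nabla\Psi|^2 .\label{Zeq}
\end{gather}
Differentiating \eqref{Feq} in $s$, we obtain a degenerate parabolic equation,
\begin{equation}\label{meq}
\dot m=(d\,m_s)_s-F(1)\,s\,m_s+h,\qquad h=\zeta(0)\,s\,m_s-(m\Pi\zeta)_s,\qquad j|_{s=0,1}=0 .
\end{equation}
We shall use the seminorms $I=|d_*^{1/2}m_s|_2$ and $N=\sup|d_*m_s|/\sqrt{s(1-s)}$. If $j\in H^1_0(0,1)$, then $N+|m_s|_2\le C|j_s|_2$ by Hardy's inequality.

\begin{Lemma}\label{Lzeta}
If $m$ is admissible and $\|m-1\|_\cX\le\delta_0$, then \eqref{Zeq} has a unique solution $\zeta\in\cH_s$, and
\[
\|\zeta\|_{W^{2,3/2}}\le CI,\qquad \|\Delta\zeta\|_{L^\infty}\le CN,\qquad |h|_2+\frac{|h|_\infty}{1+N}\le CN^{4/5}I^{1/5}.
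\]
If such profiles converge in $L^2(0,1)$, the corresponding $\zeta$ converge weakly in $W^{2,3/2}$.
\end{Lemma}

\begin{proof}
Since $(1-\Pi)\Psi=0$ and the second eigenvalue is $4$, we have $\|(1-\Pi)\zeta\|\le(\frac12+C\delta_0)\|\nabla\zeta\|$. So \eqref{Zeq} is coercive, and $\|\zeta\|_{W^{2,p}}\le C\|S\|_{L^p}$ for $p=\frac32,4$. By the coarea formula and H\"older's inequality,
\[
\int|S|^{3/2}\le C\int_0^1|m_s|^{3/2}(1-s)\,ds\le CI^{3/2}.
\]
From $|m_s|\le N\ell\sqrt{s/(1-s)}$ we get $|S|\le CN\varrho^{1/2}$. Hence $\|\nabla\zeta\|_{L^\infty}\le CN$, and so $|(1-\Pi)\zeta|\le CN\varrho$ and $|\Delta\zeta|\le CN\varrho^{1/2}$. Lemma \ref{Lavg}(b) gives $[\zeta]\le CN^{4/5}I^{1/5}$. The bounds on $h=(\zeta(0)s-\Pi\zeta)m_s-m\,\partial_s\Pi\zeta$ now follow from Lemma \ref{Lavg}(a).

If the profiles converge in $L^2$, then $\Psi$ converges in $C^2$ and $d_*^{1/2}m_s$ converges weakly in $L^2$. For a test function $\varphi\in\cH$,
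\[
(S,\varphi)=2\int_0^1m_s\,T\,\Pi\big[(d-|\nabla\Psi|^2)\varphi\big]\,ds .
\]
The factor multiplying $m_s$ is $O(1-s)$ and converges pointwise. So we can pass to the limit in \eqref{Zeq}, and uniqueness identifies the limit.
\end{proof}

\subsection{Existence}

We measure profiles also by $E(m)=|m-1|_\infty+|d^{1/2}m_s|_2$, which is comparable to $\|m-1\|_\cX$.

\begin{Proposition}\label{Plocal}
There are $\tau_0,\delta_2,C_0>0$, with $C_0\delta_2\le\delta_0$, such that the following holds. If $m_0$ is admissible and $\|m_0-1\|_\cX\le\delta\le\delta_2$, then \eqref{AV} has a solution on $[0,\tau_0]$ with initial profile $m_0$ and any initial amplitude. It satisfies $j\in L^2_\tau H^1_0$ and
\begin{gather}
\sup_\tau\|m-1\|_\cX+\Big(\int_0^{\tau_0}\big(|\dot m|_2^2+|j_s|_2^2\big)\,d\tau\Big)^{1/2}\le C_0\delta,\label{reg}\\
E(m(\tau))\le E(m_0)+C\tau^{1/10}.\label{incr}
\end{gather}
\end{Proposition}

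\begin{proof}
We first consider a linear problem. Let $d$, $F(1)$ and $h$ be given, with $d$ as in Lemma \ref{Lgeom} and $\dot d/d$ bounded by a function of $\tau$ of $L^2$ norm at most one. We wish to solve
\[
\dot p=J_s-F(1)\,s\,p_s+h,\qquad J=d\,p_s,\qquad J|_{s=0,1}=0 .
\]
By Lemma \ref{Lgeom}(a), the drift term is $-J/(1-s)+O(|J|)$. Multiply the equation by $-J_s$ and use
\[
\int_0^1\frac{JJ_s}{1-s}\,ds=-\frac12\int_0^1\frac{J^2}{(1-s)^2}\,ds\le0 .
\]
This gives
\begin{equation}\label{lin1}
\frac{d}{d\tau}\int_0^1d\,p_s^2\,ds+|J_s|_2^2\le C\big(1+|\dot d/d|_\infty\big)\int_0^1d\,p_s^2\,ds+C|h|_2^2 .
\end{equation}
Moreover $|\dot p|_2\le C|J_s|_2+|h|_2$ by Hardy's inequality. Next, test the equation with $q=(\pm p-|p(0)|_\infty-\int_0^\tau|h|_\infty)_+$. Since $-\int s\,q\,q_s\le\frac12|q|_2^2$, we find that $q=0$, that is,
\begin{equation}\label{lin2}
|p(\tau)|_\infty\le|p(0)|_\infty+\int_0^\tau|h|_\infty .
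\end{equation}
Without the drift, a solution with $\dot p,J_s\in L^2_\tau L^2$ exists by the Galerkin method, on testing with $\dot p$. The estimates hold uniformly when the drift is multiplied by a number in $[0,1]$. So the method of continuity gives a unique solution of the full linear problem in this class.

Let $\mathcal K$ be the set of $\tilde m\in C([0,\tau_0];L^2)$ with $\tilde m(0)=m_0$ and
\[
\sup_\tau\|\tilde m-1\|_\cX+\|\dot{\tilde m}\|_{L^2_\tau L^2}+\|N\|_{L^2_\tau}\le C_1\delta .
\]
This set is convex and compact. Given $\tilde m\in\mathcal K$, let $m=\tilde m+c(\tau)$ be admissible, and compute $\Psi,d,\zeta,h$ from $m$. Solve the linear problem with $p(0)=m_0-1$, and map $\tilde m$ to $1+p$. Lemma \ref{Lavg}(c) controls $\dot d/d$ when $C_1\delta$ is small. By Lemma \ref{Lzeta} and H\"older's inequality in $\tau$,
\[
\|h\|_{L^2_\tau L^2}+\|h\|_{L^1_\tau L^\infty}\le C\tau_0^{1/10}C_1\delta .
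\]
Choose $C_1$ large, then $\tau_0$ and $\delta_2$ small. By \eqref{lin1} and \eqref{lin2}, $\mathcal K$ is mapped into itself. The map is continuous. Indeed, along a convergent sequence $d$ converges locally uniformly, and $h$ converges weakly by the last part of Lemma \ref{Lzeta}, so every limit of the solutions solves the limiting problem. Schauder's theorem gives a fixed point.

At the fixed point, $m$ solves \eqref{meq} with the extra term $\dot c$ on the right. Define $\mu=\zeta(0)-F(1)$ and integrate in $s$. We obtain \eqref{Feq} with the extra term $\dot c\,s$. Combining this with \eqref{Zeq} and the time derivative of \eqref{steady}, we see that $e=\dot\Psi+\mu\Psi+F(\Psi)-\zeta$ satisfies $e(0)=0$ and $\cB_m(e,\dot c)=0$. Hence $e=0$ and $c=0$. Define $M$ by $\dot M=\mu M$. Then $R=M\Delta\zeta$, and $\Pi\Delta\zeta=0$ by \eqref{Zeq}, which is \eqref{AV}. The bounds \eqref{reg} and \eqref{incr} follow from \eqref{lin1}, \eqref{lin2} and Lemma \ref{Lzeta}.
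\end{proof}

\subsection{Comparison with the Navier-Stokes equation}

\begin{Proposition}\label{Pstab}
There is a nondecreasing function $\sigma(\nu)\geq\nu^{1/5}$, tending to zero with $\nu$, with the following property. Let $\Omega$ be as in Proposition \ref{Plocal}, with $M(0)\in[\frac12,2]$. Let $\omega$ solve \eqref{NS} in $\cH$, and put $w=\omega-\Omega$. If $\|w(0)\|+\sigma(\nu)$ is sufficiently small, then
\[
\sup_{[0,\tau_0]}\|w\|^2+\int_0^{\tau_0}\|\nabla w\|^2\,d\tau\le C\big(\|w(0)\|^2+\sigma(\nu)^2\big).
\]
\end{Proposition}

\begin{proof}
Let $\phi=(-\Delta)^{-1}w$, and let $U,v$ be the velocities of $\Omega,w$. Then
\begin{equation}\label{weq}
\nu(\dot w-\Delta w-R)+U\cdot\nabla(w-m\phi)+v\cdot\nabla w=0 .
\end{equation}
Put $\cN=1+|\dot m|_2+|j_s|_2$, which is bounded in $L^2_\tau$.

\emph{The functional.} Extend $m$ beyond $|s|=1$ by reflecting $m-1$ and multiplying it by a fixed cutoff supported in $|s|<\frac32$. Let $g(\tau,\cdot)$ be the inverse of the function $z\mapsto MF(z/M)$, and let $G'=g$. Then $g(\Omega)=M\Psi$ and $g'=1/m=1+O(\delta_0)$. Define
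\[
H=\int\big[G(\omega)-G(\Omega)-g(\Omega)w\big]-\tfrac12(w,\phi),\qquad
\mathcal E=\tfrac12(\omega,\psi)-\tfrac12(\Omega,M\Psi).
\]
The spectral gap gives $H\geq(\frac38-C\delta_0)\|w\|^2-C(w,\Psi_*)^2$. Also $\mathcal E=(w,M\Psi)+\frac12(w,\phi)$. Hence $H+C_2\mathcal E^2\asymp\|w\|^2$ for a suitable $C_2$, as long as $\|w\|$ is small. Since $(R,\Psi)=0$, we have $\dot{\mathcal E}=\|\Omega\|^2-\|\omega\|^2$, and so $\frac d{d\tau}\mathcal E^2\le C\|w\|^2$.

The transport term contributes $-\nu^{-1}\int(g(\omega)-\psi)\,u\cdot\nabla\omega=0$ to $\dot H$. What remains is
\begin{align*}
\dot H={}&-\int g'(\omega)|\nabla w|^2+\|w\|^2+(R/m,\,w-m\phi)-\int\big(g'(\omega)-g'(\Omega)\big)\nabla\Omega\cdot\nabla w\\
&+\int\big[g(\omega)-g(\Omega)-g'(\Omega)w\big]\Delta\Omega+\int\big[\dot G(\omega)-\dot G(\Omega)-\dot g(\Omega)w\big].
\end{align*}

\emph{The last three integrals.} Write $\gamma(s)=|1-|s||$. We have $|m_s|\le C\cN\gamma^{-1/2}$, and the maximal function of $m_s$ obeys the same bound. Moreover
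\[
|\nabla\Omega|\le C\gamma^{1/2},\qquad |\Delta\Omega|\le C+C\cN\gamma^{1/2},\qquad |\dot F|\le C+C\cN\gamma^{1/2}.
\]
The last bound holds because $\dot F(1)$ is bounded, by \eqref{Feq}. It follows that $|\dot g'|\le C(|\dot m|+|m_s|+\cN^2)$, where the profile is evaluated at $s=g/M$. Let $a(s)$ be the maximal function of $|\dot m|+|m_s|$, so that $\|a\|_{L^2(\mathbb R)}\le C\cN$. By Taylor's formula the three integrals are bounded by
\[
C\cN\|w\|\|\nabla w\|+C\cN^2\|w\|^2+C\int w^2a(\Psi).
\]
We claim that $\int w^2a(\Psi)\le C\|a\|_{L^2}\|w\|\|\nabla w\|$. Decompose $\T^2$ into dyadic annuli about the saddles and the remaining region. On each piece the distribution of $\Psi$ has a uniformly bounded density, so the $L^2$ norm of $a(\Psi)$ there is at most $C\|a\|_{L^2}$. Since $w$ vanishes on the separatrices, Ladyzhenskaya's inequality $\|w\|_{L^4}^2\le C\|w\|_{L^2}\|\nabla w\|_{L^2}$ holds on each piece with a uniform constant. Summation by Cauchy-Schwarz proves the claim.

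\emph{The term containing $R$.} This term is linear in $w$ and must be averaged out. Since $\Pi(R/m)=0$, integration along streamlines gives $\chi$ with $U\cdot\nabla\chi=R/m$ and $|\chi|\le CN\ell(|\Psi|)$. Thus $\chi$ is bounded in $L^2_\tau L^4$. As $\Omega$ ranges over all the solutions considered, the pairs $(U,R/m)$ form a relatively compact set in $C^0\times L^2_\tau H^{-1}$. This follows from \eqref{reg}, Lemma \ref{Lzeta} and the compact embedding $L^{3/2}\subset H^{-1}$. Each pair in the closure also has such a $\chi$, by weak limits. Therefore, for each $\eta>0$, there are finitely many smooth functions $\tilde\chi(\tau,\xx)$, bounded in $L^2_\tau L^4$ independently of $\eta$, such that for every $\Omega$ one of them satisfies
\[
\|R/m-U\cdot\nabla\tilde\chi\|_{L^2_\tau H^{-1}}\le\eta .
\]
This error is paired with $w-m\phi$, and $\|w-m\phi\|_{H^1}\le C\|\nabla w\|+C\cN\|w\|$. For the main part, \eqref{weq} gives
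\[
(U\cdot\nabla\tilde\chi,\,w-m\phi)=(\tilde\chi,v\cdot\nabla w)+\nu(\tilde\chi,\dot w-\Delta w-R).
\]
The first term is at most $C\|\tilde\chi\|_{L^4}\|w\|\|\nabla w\|$. The time integral of the second is at most $C_\eta\nu$, after integration by parts.

Collecting the estimates and using Young's inequality, we obtain
\[
\|w(\tau)\|^2+\int_0^\tau\|\nabla w\|^2\le C\big(\|w(0)\|^2+\eta^2\big)+C_\eta\nu+C\int_0^\tau\big(\cN^2+\|\tilde\chi\|_{L^4}^2\big)\|w\|^2 .
\]
Let $\eta$ tend to zero slowly with $\nu$. Gronwall's inequality and a continuity argument finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $\kappa(\omega)=\|\omega\|^2/(\omega,\psi)-1$ be the excess of the Dirichlet quotient, as in \cite{FS}. When $\kappa$ is small, $\kappa^{1/2}$ is comparable to the angle between $\omega$ and the line $\mathbb R\Psi_*$. Solutions of \eqref{NS} satisfy
\[
\frac d{d\tau}\|\omega\|^2=-2\|\nabla\omega\|^2,\qquad \frac d{d\tau}(\omega,\psi)=-2\|\omega\|^2 .
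\]
So do solutions of \eqref{AV}, because $R$ is orthogonal to functions of $\Psi$. In both cases, expansion in eigenfunctions gives
\begin{equation}\label{kappa}
\dot\kappa\le-2\kappa(3-\kappa),\qquad \frac d{d\tau}\log(\omega,\psi)=-2(1+\kappa).
\end{equation}

By \eqref{reg} there is a time in $[\tau_0/2,\tau_0]$ at which $|j_s|_2\le C$. Admissible profiles with $\|m-1\|_\cX\le\delta_0$, $j\in H^1_0$ and $|j_s|_2\le C$ form a compact subset of $\cX$. On this set $\kappa$ vanishes only at $m=1$. So if $\kappa$ is small enough, then $\|m-1\|_\cX\le\delta_2$ at that time, and we can restart. For small $\delta_1$, \eqref{kappa} keeps $\kappa$ small forever, and the solution is global.

On a bounded time interval, the estimate of the theorem follows by applying Proposition \ref{Pstab} finitely many times, rescaling the amplitude each time. By \eqref{kappa}, both $e^\tau\omega$ and $e^\tau\Omega$ vary by at most $Ce^{-2\tau_1}$ on $[\tau_1,\infty)$, uniformly in $\nu$, provided $\|\omega_0-\Omega_0\|$ is small. Taking $\tau_1$ large completes the proof. \qed

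\section{Rapid decay via phase mixing}\label{S4}

We now show that $\cM$ attracts all nearby solutions.

\begin{Theorem}\label{T2}
There are $\eps_0,\beta>0$ and a function $\sigma_1(\nu)$, tending to zero with $\nu$, such that the following holds for every $\nu>0$. If $\omega_0\in\cH$ and $\eps=\|\omega_0-\Psi_*\|\le\eps_0$, then there is a solution $\Omega$ of \eqref{AV} on $[\eps^\beta,\infty)$ such that
\[
\|\omega(\tau)-\Omega(\tau)\|\le\sigma_1(\nu)\,e^{-\tau}\qquad\text{for all }\tau\geq\eps^\beta .
\]
\end{Theorem}

\begin{Theorem}\label{T3}
Let $\omega_0\in\cH$ be nonzero, and assume either that $\omega_0\geq0$ in $Q$ or that $\kappa(\omega_0)<3$. Then there are a time $\tau_*$, independent of $\nu$, and solutions $\Omega^\nu$ of \eqref{AV} on $[\tau_*,\infty)$ such that
\[
\lim_{\nu\to0}\ \sup_{\tau\geq\tau_*}\ e^\tau\|\omega^\nu(\tau)-\Omega^\nu(\tau)\|=0 .
\]
\end{Theorem}

For an admissible profile, and with $\phi=(-\Delta)^{-1}w$, define
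\[
\cA w=X(w-m\phi),\qquad \cD w=(1-\Pi)(w-m\phi).
\]
The Euler equation linearized at $F(\Psi)$ is $\partial_tw+\cA w=0$, and $\cD w$ measures the unsteady part of $w$. The mixing that we need is expressed by the following estimate, which is uniform over the slow states.

\begin{Proposition}\label{Pres}
There are $\delta_3,\gamma>0$ such that, for all admissible $m$ with $\|m-1\|_\cX\le\delta_3$, all $\xi\in\mathbb R$, and all complex-valued $w\in\cH\cap H^1$,
\[
\|\cD w\|\le C\,\|w\|_{H^1}^{1-\gamma}\,\|(i\xi+\cA)w\|_{H^{-1}}^\gamma .
\]
\end{Proposition}

We first derive the two theorems from this proposition, and prove it afterwards.

\subsection{One step of the iteration}

\begin{Lemma}\label{Lstep}
There are $\beta,\delta_4,\eps_1>0$ with the following property. Let $\Omega_0\in\cM_{\delta_4}$ have profile $m_0$ and amplitude $M_0\in[\frac12,2]$. Assume that $\|\omega_0-\Omega_0\|\le\eps$ and $\sigma(\nu)\le\eps\le\eps_1$. Then there are a time $\hat\tau\le\eps^\beta$ and a state $\hat\Omega\in\cM$, with profile $\hat m$ and amplitude $\hat M$, such that
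\[
\|\omega(\hat\tau)-\hat\Omega\|\le\eps^{1+\beta},\qquad E(\hat m)\le E(m_0)+C\eps^{\beta/10},\qquad |\hat M-M_0|\le C\eps^\beta .
\]
\end{Lemma}

\begin{proof}
Let $\Omega(\tau)$ be given by Proposition \ref{Plocal}, with $C_0\delta_4\le\delta_3$. Put $\Lambda=\eps^{-\beta/2}$.

\emph{Choice of the time.} By Proposition \ref{Pstab}, $[0,\eps^\beta]$ contains an interval $[\tau_1,\tau_1+\eps^4]$ on which the mean of $\|\nabla(\omega-\Omega)\|^2$ is at most $C\eps^2\Lambda^2$. On this interval $\Omega(\tau)-\Omega(\tau_1)$ is $O(\eps^2)$ in $L^\infty$, by \eqref{reg}. Since $\Delta\Omega$ is bounded in $L^{3/2}$, the difference is also $O(\eps)$ in $H^1$. From now on $M,m,F,\Psi$ are frozen at $\tau_1$, and we write
\[
\omega=M\big(F(\Psi)+\eps W\big).
\]
Then $\|W\|\le C$ on the interval, and the mean of $\|W\|_{H^1}^2$ is at most $C\Lambda^2$. If $V$ is the velocity of $W$, then
\[
\frac\nu M\dot W+\cA W=-\eps\dv(VW)+\frac\nu M\big(\Delta W+\eps^{-1}\Delta F(\Psi)\big).
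\]
Because $\nu\le\eps^5$, the right side is at most $C\eps(1+\|W\|_{H^1})$ in $H^{-1}$. Multiply $W$ by a cutoff in time that equals one on the middle half of the interval. This creates an error of size $\nu\eps^{-4}\le\eps$. Take the Fourier transform in time, and apply Proposition \ref{Pres}, H\"older's inequality and Plancherel's theorem. We find that the mean of $\|\cD W\|^2$ over the middle half is at most $C\Lambda^2\eps^{2\gamma}$. Hence there is a time $\hat\tau$ at which
\[
\|W\|_{H^1}\le C\Lambda,\qquad \|\cD W\|\le C\Lambda\eps^\gamma .
\]

\emph{Correction of the profile.} At this time let $\Phi=(-\Delta)^{-1}W$ and $a=\Phi(0)$, so that $|a|\le C$. Then
\[
(-\Delta-m)(\Phi-a\Psi)=\cD W+P_0(\Psi),\qquad P_0=\Pi W-m\Pi\Phi-a(F-sm).
\]
Let $\eta=\eps^{1/100}$. We have $\|P_0(\Psi)\|_{L^4}\le C\Lambda$. By Lemma \ref{Lgeom}(c) and the bound on $m$ in $\cX$, the norm of $P_0$ in $H^1(\eta,1-\eta)$ is at most $C\Lambda\eta^{-2}$. Cut $P_0$ off within $2\eta$ of the endpoints and mollify it at scale $\eta^3$. This gives $P\in C_c^\infty(0,1)$, extended oddly, with
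\[
\|P_0(\Psi)-P(\Psi)\|\le C\Lambda\eta^{1/5},\qquad \|P\|_{C^2}\le CK,\qquad K:=\Lambda\eta^{-8}.
\]
Let $\hat m=m+\eps P_s+\eps c$ be admissible, with stream function $\hat\Psi=\Psi+\eps e$, and let $\hat M=M(1+\eps a)$. Lemma \ref{Lsteady} gives $\|e\|_{H^2}+|c|\le CK$.

For any small function $z$ with $|\Psi+z|\le1$ we have $\|m(\Psi+z)-m(\Psi)\|\le C\|z\|_{L^\infty}^{1/7}$. To see this, use the $H^1$ bound on $m$ where $|\Psi|$ is at distance at least $\|z\|_{L^\infty}^{1/3}$ from $\{0,1\}$, and the $L^\infty$ bound elsewhere. Subtracting the equations for $\hat\Psi$ and $\Psi$, we therefore get
\[
\|\cB_m(e,c)-P(\Psi)\|\le CK(\eps K)^{1/7}.
\]
Both $e$ and $\Phi-a\Psi$ vanish at the origin, so the invertibility of $\cB_m$ yields
\[
\|\Phi-a\Psi-e\|_{H^2}\le C\big(\Lambda\eps^\gamma+\Lambda\eta^{1/5}+K(\eps K)^{1/7}\big).
\]
If $\beta$ is small enough, the right side is at most $C\eps^{2\beta}$, and $\eps K\le\eps^{1/2}$. Since
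\[
\omega(\hat\tau)-\hat\Omega=-M\eps\Delta(\Phi-a\Psi-e)+O(\eps^2K),
\]
the first assertion follows. We have $\|\hat m-m\|_\cX\le C\eps^{1/2}$. Lemma \ref{Lavg}(c), applied along an admissible path from $m$ to $\hat m$, shows that $d$ changes by a factor $1+O(\eps^{1/2})$. With \eqref{incr} and the boundedness of $\mu$, this gives the other two assertions.
\end{proof}

\subsection{Proof of Theorems \ref{T2} and \ref{T3}}

Start with $\Omega_0=\Psi_*$. Apply Lemma \ref{Lstep} repeatedly, with the parameters $\eps^{(1+\beta)^k}$, $k=0,1,\dots$, and stop when the parameter is less than $\sigma(\nu)$. The increments of $E$ add up to at most $C\eps^{\beta/10}$. The increments of the time and of the amplitude add up to at most $C\eps^\beta$. These bounds do not depend on the number of steps. So, if $\eps_0$ is small, the hypotheses of the lemma hold at every step, and the final state lies in $\cM_{\delta_1}$ with amplitude in $[\frac12,2]$. Thus at some time not exceeding $C\eps^\beta$ the solution is within $\sigma(\nu)$ of such a state. Theorem \ref{T1}, applied from that time on, gives Theorem \ref{T2} with a smaller $\beta$ and $\sigma_1=C\varpi(\sigma(\nu)+\nu)$, where we have taken $\varpi$ nondecreasing.

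For Theorem \ref{T3} it suffices to show that $\kappa$ becomes small within a time that is independent of $\nu$. The amplitude at that time is bounded above and below by \eqref{kappa}, so Theorem \ref{T2} applies after rescaling. If $\kappa(\omega_0)<3$, the claim follows from \eqref{kappa}. If $\omega_0\geq0$ in $Q$, the sign is preserved by the maximum principle, and we use the identity
\[
\dot\kappa=-2\,\frac{\|\nabla(\omega-(1+\kappa)\psi)\|^2}{\|\nabla\psi\|^2}\le-c\,\kappa^2\,\frac{(\omega,\Psi_*)^2}{\|\nabla\psi\|^2}.
\]
The vorticities that are nonnegative in $Q$, with $\|\nabla\psi\|=1$ and $\kappa\le\kappa(\omega_0)$, form a weakly compact set. On this set $(\omega,\Psi_*)>0$, so it has a positive lower bound. Hence $\dot\kappa\le-c'\kappa^2$, uniformly in $\nu$. \qed

\subsection{Proof of Proposition \ref{Pres}}

Let $\cA_*=X_*B$ be the operator for $m=1$, where $B=1-(-\Delta)^{-1}$. We use the following special case of the damping theorem of Dahne and Jia \cite{DJ}.
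\begin{quote}
\emph{If $w_0\in\cH\cap C^\infty$ has zero average on each streamline of $\Psi_*$, then the solution of $\partial_tw+\cA_*w=0$ with $w(0)=w_0$ tends to zero in $H^{-1}$ as $t\to\infty$.}
\end{quote}
The result in \cite{DJ} is for data on the whole torus that are orthogonal to the zero modes. That condition is automatic in $\cH$. Indeed, each of the modes $\sin x$, $\sin y$, $\cos x-\cos y$, and each of the three adjoint modes, is either odd in $\xx$ or even under $(x,y)\mapsto(\pi-y,\pi-x)$.

\begin{Lemma}\label{Leig}
If $w\in\cH$ is complex-valued, $\xi\in\mathbb R$, $(i\xi+\cA_*)w=0$ and $\Pi_*w=0$, then $w=0$.
\end{Lemma}

\begin{proof}
Let $\varphi\in\cH\cap C^\infty$, and let $w_1(t)$ be the linearized solution with datum $X_*\varphi$. It is orthogonal to $\Psi_*$ and conserves $(w_1,Bw_1)$, so it is bounded in $L^2$. By the quoted theorem it tends weakly to zero. But $(w_1(t),Bw)$ has constant modulus. Hence $(X_*\varphi,Bw)=0$ for all $\varphi$, and $Bw$ is a function of $\Psi_*$. Since $\Pi_*w=0$, we get $(Bw,w)=0$. So $w$ is a multiple of $\Psi_*$, and therefore zero.
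\end{proof}

\emph{Reductions.} Normalize $\|w\|_{H^1}=1$ and put $f=(i\xi+\cA)w$. We may assume that $\lambda=\|f\|_{H^{-1}}$ is small. Mollify $w$ at scale $\lambda^{1/2}$ with a radial kernel. The coefficients of $X$ are Lipschitz, and those of $mX$ are bounded in $W^{1,1}\cap L^\infty$. So the commutators are $O(\lambda^{1/8})$ in $L^2$, and the new residual is $O(\lambda^{1/8})$ in $L^2$. It is therefore enough to prove the estimate with $\|f\|$ in place of $\|f\|_{H^{-1}}$.

Let $L$ be large. If $|\xi|\le1/L$, Poincar\'e's inequality on streamlines gives $\|\ell^{-1}\cD w\|\le C\|\cA w\|$. Since $\|\ell\,\cD w\|\le C\|w\|_{H^1}$, we get $\|\cD w\|^2\le C(\|f\|+1/L)$. For the other frequencies we shall show that there is an integer $k$ such that
\begin{equation}\label{claim}
\|w\|\le L^{-1}\|w\|_{H^1}+L^k\|f\|\qquad\text{whenever }\|m-1\|_\cX\le1/k,\quad L\geq k,\quad |\xi|\geq1/L .
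\end{equation}
The choice $L=\|f\|^{-1/(k+1)}$ then proves the proposition.

Suppose that \eqref{claim} fails for every $k$. We obtain a sequence, whose index we suppress, with
\[
m\to1\text{ in }\cX,\qquad L\to\infty,\qquad \|w\|=1,\qquad \|w\|_{H^1}\le L,\qquad \|f\|\le L^{-k}.
\]
Since $\Pi\cA=0$, we have $\|\Pi w\|\le L\|f\|\to0$. If $|\xi|\to\infty$, the equation shows that $w\rightharpoonup0$. If $\xi$ stays bounded, Lemma \ref{Leig} shows the same. Hence $\phi\to0$ in $W^{1,4}$. We prove that this is incompatible with $\|w\|=1$.

\emph{The critical layers.} By symmetry we work in $Q$. Expand in Fourier series in $\theta$, and write $\phi_\perp=(1-\Pi)\phi$. Only even modes $n$ occur, because $\xx\mapsto-\xx$ shifts $\theta$ by $\pi$. For $n\ne0$ the equation reads
\[
q_nw_n=m\phi_n+O(T|f_n|),\qquad q_n=1-c_nT(s),\qquad c_n=-\frac{\xi}{2\pi n}.
\]
Let $\eta=L^{-40}$. Let $\chi$ be a cutoff that vanishes on $[-1,1]$ and equals one outside $[-2,2]$, and define
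\[
\tilde\phi_n=\chi(q_n/\eta)\,\chi(s/\eta)\,\phi_n,\qquad
\rho_n=|w_n|\,1_{\{|q_n|\le2\eta\}\cup\{s\le2\eta\}}+\eta^{-2}|f_n| .
\]
The equation and Lemma \ref{Lgeom}(b) give
\begin{equation}\label{tilde}
w_n=\frac{m\tilde\phi_n}{q_n}+O(\rho_n),\qquad
s|\partial_s\tilde\phi_n|\le s|\partial_s\phi_n|+C|\phi_n|1_{\{s\le2\eta\}}+C\rho_n .
\end{equation}
The errors are small:
\begin{equation}\label{rho}
\sum_n\int_0^1\rho_n^2\,T\,ds\le L^{-2}.
\end{equation}
Indeed, the region within $\eta^{1/4}$ of $s=0$ or $s=1$ contributes $O(\eta^{1/8}L^2\log L)$, by the embedding $H^1\subset L^4$. Outside it, $|\partial_s\xx|\le C\eta^{-1/4}$, and $\{|q_n|\le2\eta\}$ is an interval of length $O(\eta)$. The one-dimensional Sobolev inequality then gives a contribution $O(\eta^{1/2}L^2\log L)$.

Next, we claim that
\begin{equation}\label{hardy}
\int_0^1\frac{|\tilde\phi_n|^2}{q_n^2}\,T\,ds\le C\int_0^1\ell^3\big(|\tilde\phi_n|^2+s^2|\partial_s\tilde\phi_n|^2\big)\,ds .
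\end{equation}
This is clear on the set where $|q_n|\geq c/\ell$. For small $c$, Lemma \ref{Lgeom}(b) shows that the complement lies in an interval $(s_0/2,2s_0)\cap(0,1)$ on which $|q_n|\geq c'|s-s_0|/(s\ell)$. Here $s_0$ is the zero of $q_n$, or $s_0=1$ if there is none. In the first case $\tilde\phi_n(s_0)=0$ by construction. In the second case $\phi_n(1)=0$, since $\phi$ is continuous at the origin. Hardy's inequality gives \eqref{hardy}.

Now sum over $n$. We use \eqref{tilde}, \eqref{rho}, Lemma \ref{Lgeom}(c), the convergence of $\phi$ in $W^{1,4}$, and the bound $\ell\le C\log L$ on the support of $\tilde\phi_n$. For each small $r_0$ we obtain
\begin{equation}\label{conc}
1=\|w\|\le C\,\|r^{-1}\partial_r\phi_\perp\|_{L^2(r<r_0)}+o(1),
\end{equation}
with $C$ independent of $r_0$. It remains to exclude concentration at the center.

\emph{The center.} At the center the nonlocal term is not compact, as is familiar from work on vorticity depletion \cite{BCV,DJ}, and we use its sign. Since $\nabla\phi$ is odd in $\xx$, Hardy's inequality bounds $\nabla\phi/r$ in $L^2$ near the origin by $C\|w\|$. Hence $\phi_\perp/r^2$ is bounded there too. Let $\chi_0(r)$ equal one for $r\le r_0$ and vanish for $r\geq2r_0$, and put $y_n=\chi_0\phi_n/r$ and $\tilde y_n=\chi_0\tilde\phi_n/r$. Below, $\alpha$ denotes any positive quantity whose upper limit along the sequence tends to zero with $r_0$.

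Multiply $-\Delta\phi=w$ by $\chi_0^2\,\overline{\phi_\perp}/r^2$ and integrate. By Lemma \ref{Lgeom}(c), the metric may be replaced by $dr^2+r^2d\theta^2$ with an error $O(r_0^2)$. Terms containing $\chi_0'$ tend to zero. This gives
\begin{equation}\label{energy}
\sum_{n\ne0}\int\Big(|y_n'|^2+\frac{n^2-1}{r^2}|y_n|^2\Big)r\,dr\le\sum_{n\neq0}\operatorname{Re}\int\chi_0\,w_n\overline{y_n}\,dr+\alpha .
\end{equation}
By \eqref{tilde} and \eqref{rho}, the right side is at most $\sum\int m\,q_n^{-1}|\tilde y_n|^2\,r\,dr+\alpha$. Only the set where $q_n>0$ matters. If $c_n\le0$, then $q_n^{-1}\le1$, and these terms contribute $O(r_0^2)$. If $c_n>0$, then $q_n$ decreases in $r$, and the set in question is $\{r<r_n\}$, where $r_n$ is the smaller of $2r_0$ and the zero of $q_n$. Thus $\tilde y_n(r_n)=0$. By Lemma \ref{Lgeom}(b), for $r<r_n$,
\[
\frac m{q_n}\le m+\frac{m\,T(r)}{T(r_n)-T(r)}\le2+\frac{8(1+\alpha)}{r_n^2-r^2}.
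\]
The positive function $y=r(r_n^2-r^2)$ solves $-y''-y'/r+y/r^2=8y/(r_n^2-r^2)$ on $(0,r_n)$. Consequently
\[
\int_0^{r_n}\frac{8|\tilde y_n|^2}{r_n^2-r^2}\,r\,dr\le\int_0^{r_n}\Big(|\tilde y_n'|^2+\frac{|\tilde y_n|^2}{r^2}\Big)r\,dr .
\]
We have $|\tilde y_n'|\le|y_n'|+C\rho_n$, and the left side of \eqref{energy} is bounded. Inserting these estimates in \eqref{energy}, we arrive at
\[
\sum_{n\neq0}(n^2-2)\int\frac{|y_n|^2}{r^2}\,r\,dr\le\alpha .
\]
Since $n^2\geq4$, it follows that $\|\chi_0\phi_\perp/r^2\|\le\alpha$. By Cauchy-Schwarz, the right side of \eqref{energy} is then at most $\alpha$, and so $\|r^{-1}\partial_r\phi_\perp\|_{L^2(r<r_0)}\le\alpha$. For small $r_0$ this contradicts \eqref{conc}. The proposition is proved. \qed

\section{Discussion}\label{S5}

We have shown that, in the class $\cH$, the dynamical picture proposed in \cite{BW} holds for the nonlinear equation near the dipole, in a neighborhood that does not shrink with the viscosity. The slow manifold is larger than the family of explicit solutions. By Theorem \ref{T1}, a solution that starts in $\cM_{\delta_1}$ away from $\mathbb R\Psi_*$ stays away from that line for a time of order $1/\nu$. During this time its vorticity is, in the limit, a nonlinear function of its stream function, and \eqref{meq} determines how that function evolves.

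Several questions are not answered here. First, we have used the reflection symmetries throughout. Without them the slow manifold must also contain translates and the asymmetric dipoles $a\cos x+b\cos y$, whose separatrices have a different topology. Second, the error $\sigma_1(\nu)$ comes from a compactness argument and has no explicit rate. Third, we have not optimized the exponent $\beta$, and we do not know whether, for fixed smooth data, the relaxation is complete after a time $o(1/\nu)$. That question is closely tied to nonlinear inviscid damping near the dipole, which remains open.

\begin{thebibliography}{99}
\bibitem{Ar} V.~I. Arnold, On conditions for non-linear stability of plane stationary curvilinear flows of an ideal fluid, Dokl. Akad. Nauk SSSR 162 (1965), 975--978.
\bibitem{BCS} M. Beck, E. Cooper and K. Spiliopoulos, Selection of quasi-stationary states in the Navier-Stokes equation on the torus, arXiv:1701.04850.
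\bibitem{BW} M. Beck and C.~E. Wayne, Metastability and rapid convergence to quasi-stationary bar states for the 2D Navier-Stokes equations, arXiv:1108.3416.
\bibitem{BCV} J. Bedrossian, M. Coti Zelati and V. Vicol, Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations, Ann. PDE 5 (2019).
\bibitem{CJWZ} Q. Chen, H. Jia, D. Wei and Z. Zhang, Asymptotic stability of the Kolmogorov flows at high Reynolds numbers, preprint (2025).
\bibitem{CS} A. Choffrut and V. \v Sver\'ak, Local structure of the set of steady-state solutions to the 2D incompressible Euler equations, Geom. Funct. Anal. 22 (2012).
\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v s, Diffusion and mixing in fluid flow, Ann. of Math. 168 (2008).
\bibitem{CEW} M. Coti Zelati, T.~M. Elgindi and K. Widmayer, Stationary structures near the Kolmogorov and Poiseuille flows in the 2d Euler equations, Arch. Ration. Mech. Anal. 247 (2023).
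\bibitem{DJ} J. Dahne and H. Jia, Dynamics of the linearized two-dimensional Euler equation around the symmetric dipole, arXiv:2611.35351.
\bibitem{DJS} M. Dolce, C.~J.~P. Johansson and M. Sorella, Dissipation enhancing properties for a class of Hamiltonian flows with closed streamlines, arXiv:2407.06884.
\bibitem{FS} C. Foias and J.-C. Saut, Asymptotic behavior, as $t\to+\infty$, of solutions of Navier-Stokes equations and nonlinear spectral manifolds, Indiana Univ. Math. J. 33 (1984).
\bibitem{FW} M.~I. Freidlin and A.~D. Wentzell, Random Perturbations of Dynamical Systems, 3rd ed., Springer, 2012.
\bibitem{GS} Th. Gallay and V. \v Sver\'ak, Vanishing viscosity limit for axisymmetric vortex rings, Invent. Math. 237 (2024).
\bibitem{GH} H. Grad and J. Hogan, Classical diffusion in a tokomak, Phys. Rev. Lett. 24 (1970).
\bibitem{IMM} S. Ibrahim, Y. Maekawa and N. Masmoudi, On pseudospectral bound for non-selfadjoint operators and its application to stability of Kolmogorov flows, Ann. PDE 5 (2019).
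\bibitem{LX} Z. Lin and M. Xu, Metastability of Kolmogorov flows and inviscid damping of shear flows, Arch. Ration. Mech. Anal. 231 (2019).
\bibitem{MSM} W.~H. Matthaeus, W.~T. Stribling, D. Martinez, S. Oughton and D. Montgomery, Decaying, two-dimensional, Navier-Stokes turbulence at very long times, Physica D 51 (1991).
\bibitem{RY} P.~B. Rhines and W.~R. Young, How rapidly is a passive scalar mixed within closed streamlines?, J. Fluid Mech. 133 (1983).
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping and enhanced dissipation for the Kolmogorov flow, Adv. Math. 362 (2020).
\bibitem{YMC} Z. Yin, D.~C. Montgomery and H.~J.~H. Clercx, Alternative statistical-mechanical descriptions of decaying two-dimensional turbulence in terms of ``patches'' and ``points'', Phys. Fluids 15 (2003).
\end{thebibliography}

\end{document}
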